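\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Fbar}{{\overline{\mathbb F}_2}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\diag}{\operatorname{diag}}
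\newcommand{\Frob}{\operatorname{Fr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}

\begin{document}
\title{Ranks of CM abelian varieties over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question of Frey and Jarden asks whether every nonzero abelian variety $A$ over a number field $K$ has infinite rank over $K\Q^{\ab}$. We prove that if $A$ has complex multiplication over $K$, then this holds after replacing $K$ by a finite abelian extension $K'$. More precisely, the $K'$-points of the quadratic twist of $A$ by $d$ are Zariski dense for every squarefree product $d$ of rational primes from a set of positive density. In particular, $A$ has infinite rank over $K^{\ab}$. There is no restriction on the dimension, the CM field or the CM type. We prove the analogous result for products of quotients of Jacobians of Shimura curves.
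\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section: introduction}

Let $A$ be a nonzero abelian variety over a number field $K$, and let $K^{\ab}$ be the maximal abelian extension of $K$. The rank of $A$ over an algebraic extension $L/K$ is the dimension of $A(L)\otimes\Q$. Frey and Jarden \cite{FJ74} asked whether every nonzero abelian variety over $\Q$ has infinite rank over $\Q^{\ab}$; see also \cite[Question 4.4]{BFP23}. By restriction of scalars, this is the same as asking whether $A$ has infinite rank over $K\Q^{\ab}$ for all $K$ and all $A$. The question is also studied, and is also open, with the larger field $K^{\ab}$ in place of $K\Q^{\ab}$.

For a positive squarefree integer $d$, let $\chi_d$ be the character of $G_\Q$ attached to $\Q(\sqrt d)$ and let $A^{(d)}$ be the twist of $A$ by $\chi_d$. For a finite extension $K'/K$ we identify
\begin{equation}\label{equation: twist}
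A^{(d)}(K')=\{P\in A(\Qbar) : \sigma P=\chi_d(\sigma)P \text{ for all }\sigma\in G_{K'}\}.
\end{equation}

We shall consider two classes of abelian varieties. We say that $A$ \emph{has complex multiplication over $K$} if $\End(A)\otimes\Q$ contains a commutative semisimple $\Q$-algebra of dimension $2\dim A$. We say that $A$ \emph{comes from a Shimura curve} if there are a totally real field $F$ and a totally imaginary quadratic extension $E/F$ with $E\subseteq K$, such that $A$ is the base change to $K$ of a quotient over $F$ of the Jacobian of a Shimura curve attached to a quaternion $F$-algebra containing $E$. These curves are recalled in \S\ref{section: preliminaries}.

\textbf{Main result.} We prove the following theorem.

\begin{theorem}\label{theorem: main}
Let $A$ be a nonzero abelian variety over a number field $K$. Suppose that $A$ is isogenous over $K$ to a product of abelian varieties, each of which either
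\begin{enumerate}[i)]
\item comes from a Shimura curve, or
\item has complex multiplication over $K$.
\end{enumerate}
Then there exist a finite abelian extension $K'/K$ and a set $\cQ$ of rational primes of positive density such that $A^{(d)}(K')$ is Zariski dense in $A^{(d)}$ for every product $d$ of distinct primes in $\cQ$.
\end{theorem}

The points are obtained from CM points on Shimura curves, and they are shown to have infinite order by a congruence modulo $2$. Such congruences go back to Heegner and Birch \cite{Bir70}, and were developed for elliptic curves over $\Q$ by Coates, Li, Tian and Zhai \cite{CLTZ15} and by Kriz and Li \cite{KL19}. Those results carry hypotheses on the $2$-torsion and on the $2$-divisibility of a particular point. We avoid both by working in the lattice spanned by all CM points at once. This is similar in spirit to the choice of a Fourier coefficient of minimal valuation by Ono and Skinner \cite{OS98}.

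\textbf{Applications.} Points on distinct twists are independent, so Theorem \ref{theorem: main} has the following consequence.

\begin{corollary}\label{corollary: FJ}
Let $A$ be a nonzero abelian variety over a number field $K$.
\begin{enumerate}[i)]
\item If $A$ has complex multiplication over $K$, then $A$ has infinite rank over $K^{\ab}$, and so does every nonzero quotient of $A$ defined over $K^{\ab}$.
\item If $A$ has complex multiplication over some finite extension of $K$, then $A$ has infinite rank over a finite extension of $\Q^{\ab}$. In fact, there are a finite extension $K'/K$ and primes $q_1,q_2,\dots$ such that the rank of $A$ over $K'(\sqrt{q_1},\dots,\sqrt{q_k})$ is at least $2^k$ for every $k$.
\end{enumerate}
\end{corollary}

Thus, for abelian varieties with complex multiplication over $K$, the question over $K^{\ab}$ has a positive answer, and the question over $K\Q^{\ab}$ has a positive answer after a finite abelian extension of $K$. We do not know how to remove this extension; see Question \ref{question: final}.

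The earlier unconditional results on the question are mostly geometric. They treat Jacobians of abelian covers of the projective line and their quotients, by specialising the cover; see Rosen and Wong \cite{RW02} and Petersen \cite{Pet06}. Over $K\Q^{\ab}$ the question is difficult even for elliptic curves, for which Im and Larsen \cite{IL13} obtained results over certain fields of degree at most $4$. On the automorphic side, Cornut and Vatsal \cite{CV07} and Burungale and Disegni \cite{BD20} prove nonvanishing theorems for CM points in anticyclotomic towers. We have not found Corollary \ref{corollary: FJ} $i)$ in the literature, but it is close to their results. Part $ii)$ and Theorem \ref{theorem: main} are of a different nature, since an anticyclotomic tower of $p$-power conductor meets $K'\Q^{\ab}$ in a number field.

Theorem \ref{theorem: main} applies to products, and so it also yields simultaneous twists of positive rank.

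\begin{corollary}\label{corollary: elliptic}
Let $C_1,\dots,C_s$ be elliptic curves. Suppose that each is either defined over $\Q$, or defined over a totally real number field and has nonintegral $j$-invariant. Then there exist a number field $K'$ containing their fields of definition and a set $\cQ$ of primes of positive density such that all of $C_1^{(d)}(K'),\dots,C_s^{(d)}(K')$ are infinite for every product $d$ of distinct primes in $\cQ$.
\end{corollary}

This should be compared with a theorem of Im \cite{Im13}, which treats four arbitrary elliptic curves and allows twists by elements of $K'$.

\textbf{Outline of the article.} In \S\ref{section: preliminaries} we recall what we need about Shimura curves and prove three elementary lemmas. In \S\ref{section: case i} we treat case $i)$ of Theorem \ref{theorem: main}, which is the core of the argument. We reduce the lattice of CM points modulo $2$ and show that the resulting Galois module contains characters of arbitrarily large odd order. For such a character one can find rational primes $q$ such that the factor in the norm relation is nonzero modulo $2$ at \emph{all} the primes above $q$. This is what allows us to twist by rational integers. In \S\ref{section: case ii} we reduce case $ii)$ to case $i)$ by comparing algebraic Hecke characters. In \S\ref{section: consequences} we deduce the corollaries.

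\textbf{Notation and terminology.} Number fields are subfields of a fixed algebraic closure $\Qbar$, and $G_K\coloneqq\Gal(\Qbar/K)$. For an abelian variety $A$ over $K$, the ring $\End(A)$ consists of the endomorphisms defined over $K$, and $A$ is simple if it is simple over $K$. We write $V_\ell(A)$ for the rational Tate module. For a finite dimensional $\Q$-algebra or an order $R$, we put $\widehat R\coloneqq R\otimes\widehat\Z$. The localisation of $\Z$ at $2$ is $\Z_{(2)}$. Densities are Dirichlet densities.

\section{Preliminaries}\label{section: preliminaries}

The facts on Shimura curves recalled here are due to Shimura \cite{Shi67}; see also \cite{Car86a}, \cite[\S\S1--2]{Nek07} and \cite[Chapter 3]{YZZ13}.

Let $F$ be a totally real field and $B$ a quaternion algebra over $F$ which is split at exactly one real place. Embed $\Qbar$ in $\C$ so as to induce that place on $F$. A compact open subgroup $U\subseteq\widehat B^\times$ determines a smooth projective curve $X$ over $F$ with
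$$
X(\C)=B^\times\backslash\big((\C\smallsetminus\R)\times\widehat B^\times/U\big),
$$
where the cusps are to be added if $B=\mathrm M_2(\Q)$. The group $G_F$ permutes the geometric components of $X$ transitively. Two points $[z,b]$ and $[z,b']$ lie on the same component if and only if the reduced norms of $b$ and $b'$ agree in $F^\times_{>0}\backslash\widehat F^\times/\nr(U)$. The Jacobian $J$ of $X$ is an abelian variety over $F$. Its geometric points are the classes of divisors having degree $0$ on every geometric component.

Let $E\subseteq B$ be a totally imaginary quadratic extension of $F$, let $c$ be its nontrivial automorphism, and put $G\coloneqq\Gal(E^{\ab}/E)$. Let $z\in\C\smallsetminus\R$ be a fixed point of $E^\times$. Its stabiliser in $B^\times$ is $E^\times$. We write $[b]$ for $[z,b]$, and call these the CM points. They are defined over $E^{\ab}$. For a suitable choice of $z$ and of the sign of the Artin map $\rec\colon\widehat E^\times\to G$, Shimura's reciprocity law reads
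\begin{equation}\label{equation: reciprocity}
\rec(t)[b]=[tb]\qquad(t\in\widehat E^\times,\ b\in\widehat B^\times).
\end{equation}
Neither choice will matter. Let $\cD$ be the group of divisors supported on CM points which have degree $0$ on every geometric component.

Fix a finite set $\Sigma$ of primes of $F$, containing those above $2$ and those of bad reduction for $J$, such that $U=U_\Sigma\times\prod_{\q\notin\Sigma}U_\q$, where for $\q\notin\Sigma$ the algebra $B_\q$ is split and $U_\q$ is the unit group of a maximal order containing $\cO_{E,\q}$. For $\q\notin\Sigma$ with uniformiser $\varpi$, write $U_\q\diag(\varpi,1)U_\q=\bigsqcup_i g_iU_\q$. The Hecke correspondences
$$
T_\q[b]=\sum_i[bg_i],\qquad S_\q[b]=[b\varpi]
$$
preserve $\cD$, commute with $G$, and define elements of $\End(J)$. The automorphism $S_\q$ only depends on the class of $\varpi$ in the finite group $\widehat F^\times/F^\times(U\cap\widehat F^\times)$. Let $F_U$ be the class field of $F$ attached to this group. After enlarging $\Sigma$, the Eichler--Shimura relation holds at every $\q\notin\Sigma$. We only need it when $S_\q=1$, in which case it says that
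\begin{equation}\label{equation: ES}
\Frob_\q^2-T_\q\Frob_\q+\Nm(\q)=0\quad\text{on }V_2(J).
\end{equation}

Suppose that $\q\notin\Sigma$ lies over a rational prime $q$ which splits completely in $E$, and write $\q\cO_E=\fQ\overline\fQ$. We fix an isomorphism $B_\q\simeq\mathrm M_2(\Q_q)$ under which $U_\q=\GL_2(\Z_q)$ and $t\in E_\q$ becomes $\diag(t_\fQ,t_{\overline\fQ})$. We put
$$
\sigma_\fQ\coloneqq\rec(\diag(q,1)),\qquad\sigma_{\overline\fQ}\coloneqq\rec(\diag(1,q)).
$$
Up to simultaneous inversion, these are Frobenius elements at $\fQ$ and $\overline\fQ$. For $a\in\F_q$, let $g_{\q,a}\in B_\q^\times$ be the matrix $\smat q{\tilde a}01$, where $\tilde a\in\Z_q$ lifts $a$. The coset $g_{\q,a}U_\q$ does not depend on the lift, and
\begin{equation}\label{equation: torus action}
\diag(u,u')\,g_{\q,a}U_\q=g_{\q,ua/u'}U_\q\qquad(u,u'\in\Z_q^\times).
\end{equation}
The following is the usual norm relation.

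\begin{lemma}\label{lemma: norm relation}
If $b\in\widehat B^\times$ has component $1$ at $\q$, then
$$
\sum_{a\in\F_q^\times}[b\,g_{\q,a}]=(T_\q-\sigma_\fQ-\sigma_{\overline\fQ})[b].
$$
\end{lemma}

\begin{proof}
The cosets defining $T_\q$ are represented by the $g_{\q,a}$ with $a\in\F_q^\times$, together with $\diag(q,1)$ and $\diag(1,q)$. The last two elements lie in $E_\q^\times$ and commute with $b$, so \eqref{equation: reciprocity} applies to them.
\end{proof}

By a \emph{stable quotient} of $J$ we mean a nonzero quotient of $J$ by an abelian subvariety over $F$ which is stable under $\End(J)$. The Hecke correspondences act on such a quotient.

\begin{lemma}\label{lemma: even}
Let $A$ be a stable quotient of $J$. If $\q\notin\Sigma$ splits completely in $F_U$ and in $F(A[2])$, then $T_\q\in2\End(A)$.
\end{lemma}

\begin{proof}
We have $S_\q=1$, so \eqref{equation: ES} holds on the $2$-adic Tate module of $A$, and hence on $A[2]$. Since $\Frob_\q$ is trivial on $A[2]$ and $\Nm(\q)$ is odd, $T_\q$ kills $A[2]$. It therefore factors through multiplication by $2$.
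\end{proof}

The last lemma of this section is a form of Sah's argument in Kummer theory.

\begin{lemma}\label{lemma: divisibility}
Let $A$ be an abelian variety over $E$, and put
$$
M\coloneqq\big(A(E^{\ab})/A(E^{\ab})_{\tors}\big)\otimes\Z_{(2)}.
$$
Then $\bigcap_{k\geq0}2^kM=0$.
\end{lemma}

\begin{proof}
Let $y$ lie in the intersection. Choose a finite abelian extension $L/E$ such that $y$ belongs to the image $M_L$ of $A(L)\otimes\Z_{(2)}$, and put $H\coloneqq\Gal(E^{\ab}/L)$. Let $\sigma_0\in G_L$ be a Frobenius element at a prime of good reduction and odd residue characteristic. Let $P\in\Z[T]$ be its characteristic polynomial on $V_2(A)$. Then $P(\sigma_0)$ kills $A[2^\infty]$, and $m\coloneqq P(1)$ is nonzero.

We claim that $mM^H\subseteq M_L$. Up to an odd multiple, an element of $M^H$ is the class of a point $x\in A(E^{\ab})$ such that $\sigma x-x$ is torsion for all $\sigma\in H$. The point $x'\coloneqq P(\sigma_0)x$ differs from $mx$ by a torsion point. As $H$ is abelian,
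$$
\sigma x'-x'=P(\sigma_0)(\sigma x-x),
$$
and this is a torsion point of odd order. Since $x'$ has finitely many conjugates, an odd multiple of $x'$ lies in $A(L)$. This proves the claim.

Since $M$ is torsion free, $2^{-k}y$ belongs to $M^H$ for every $k$. Hence $my\in\bigcap_k2^kM_L$, which vanishes by the Mordell--Weil theorem.
\end{proof}

\section{Proof of Theorem \ref{theorem: main}: case $i)$}\label{section: case i}

Keep the notation of \S\ref{section: preliminaries}. Let $A$ be a stable quotient of $J$, and let $M$ be as in Lemma \ref{lemma: divisibility}. Taking divisor classes gives a $G$-equivariant homomorphism
$$
\cl\colon\cD\longrightarrow A(E^{\ab})
$$
which commutes with the $T_\q$. Let $\Lambda\subseteq M$ be the $\End(A)\otimes\Z_{(2)}$-submodule generated by the image of $\cl$, and define
$$
V\coloneqq(\Lambda/2\Lambda)\otimes_{\F_2}\Fbar.
$$
The space $V$ carries commuting actions of $G$ and $\End(A)$, and each of its vectors has an open stabiliser in $G$. We say that a character $\eta\colon G\to\Fbar^\times$ \emph{occurs in $V$} if there is a nonzero $v\in V$ with $\sigma v=\eta(\sigma)v$ for all $\sigma\in G$. To such a character we attach the character $\eta^-$ of $G$ given by
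$$
\eta^-(\rec(t))\coloneqq\eta\big(\rec(t/c(t))\big).
$$
In particular, $\eta^-(\sigma_\fQ)=\eta(\sigma_\fQ)/\eta(\sigma_{\overline\fQ})$.

Our first aim is to show that the order of $\eta^-$ is unbounded. Fix a prime $\fl\notin\Sigma$ of $F$ lying over an odd rational prime $\ell$ which splits completely in $E$. For $u\in\Z_\ell^\times$ put $\gamma(u)\coloneqq\rec(\diag(u,1))$, where the matrix is taken in $B_\fl^\times$. For $k\geq1$, let $\Gamma_k$ be the pro-$\ell$ group $\gamma(1+\ell^k\Z_\ell)$. The proof of the next lemma follows an argument of Nekov\'a\v r and Schappacher \cite{NS99}.

\begin{lemma}\label{lemma: nontrivial action}
For every $k\geq1$, the group $\Gamma_k$ acts nontrivially on $\Lambda$.
\end{lemma}

\begin{proof}
For $a\in\Q_\ell$, let $n(a)\coloneqq\smat1a01\in B_\fl^\times$ and $x_a\coloneqq[n(a)]$. The point $x_a$ only depends on $a$ modulo $\Z_\ell$. All the $x_a$ lie on one geometric component $X^0$ of $X$, and $\gamma(u)x_a=x_{ua}$ by \eqref{equation: reciprocity}.

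We first show that the fibres of the map $a\mapsto x_a$ on $\Q_\ell/\Z_\ell$ have at most $w$ elements, where $w$ is the number of roots of unity in $E$. If $x_a=x_{a'}$, then $n(-a')\,e\,n(a)\in U$ for some $e\in E^\times$. As $U$ is compact, $e$ is a unit away from $\fl$. Writing $\diag(e_1,e_2)$ for its component at $\fl$, we have
$$
\begin{pmatrix}e_1&e_1a-e_2a'\\0&e_2\end{pmatrix}\in\GL_2(\Z_\ell).
$$
So $e\in\cO_E^\times$ and $a'\equiv(e_1/e_2)a$ modulo $\Z_\ell$. Now $e_1/e_2$ is the image of $e/c(e)$, which is a root of unity because $e$ is a unit of a CM field. This gives the bound.

Next let $L\subseteq E^{\ab}$ be the extension of $E$ generated by all the $x_a$. We claim that $A(L)_{\tors}$ is finite. Let $\p\notin\Sigma$ be inert in $E$. By \eqref{equation: reciprocity}, the group $\cO_{E,\p}^\times$ fixes every $x_a$, and a uniformiser of $F_\p$ acts on these points as $S_\p$, which has finite order. Thus the decomposition group of $\p$ in $\Gal(L/E)$ is finite, and the residue fields of $L$ above $\p$ are finite. As $A$ has good reduction at $\p$, the torsion of $A(L)$ of order prime to the residue characteristic is finite. The claim follows by using two such primes of different residue characteristics.

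Finally, let $f\colon X^0\to A_\Qbar$ be the morphism sending $x$ to the image of the class of $x-x_0$. It is nonconstant, since $G_F$ permutes the components of $X$ transitively and the nonzero map $J\to A$ is defined over $F$. Hence its fibres have at most $\delta$ points for some $\delta$.

Suppose that $\Gamma_k$ acts trivially on $\Lambda$. As $\gamma(u)$ fixes $x_0$, we get
$$
f(x_{ua})-f(x_a)=\gamma(u)f(x_a)-f(x_a)\in A(L)_{\tors}
$$
for all $a\in\Q_\ell$ and $u\in1+\ell^k\Z_\ell$. For $a=\ell^{-m}$ with $m\geq k$, the element $ua$ takes $\ell^{m-k}$ values modulo $\Z_\ell$. Therefore $\ell^{m-k}\leq w\,\delta\,\#A(L)_{\tors}$ for every $m\geq k$, which is absurd.
\end{proof}

\begin{proposition}\label{proposition: large order}
For every $k\geq1$, there is a character $\eta$ occurring in $V$ such that $\eta^-$ has order at least $\ell^k$.
\end{proposition}

\begin{proof}
Every $\Gamma_k$-orbit in $\Lambda$ is finite of odd cardinality. Averaging over orbits therefore gives a $G$-equivariant projector onto $\Lambda^{\Gamma_k}$, and a decomposition $\Lambda=\Lambda^{\Gamma_k}\oplus\Lambda'$. By Lemma \ref{lemma: nontrivial action} we have $\Lambda'\neq0$, and then Lemma \ref{lemma: divisibility} gives $\Lambda'\neq2\Lambda'$. Thus $V'\coloneqq(\Lambda'/2\Lambda')\otimes\Fbar$ is a nonzero $G$-stable direct summand of $V$. It has no nonzero $\Gamma_k$-invariants, because the averaging operator kills it.

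The $G$-span of a nonzero vector of $V'$ is finite dimensional. Since $G$ is abelian, this span contains a common eigenvector, whose character $\eta$ is nontrivial on $\Gamma_k$. It follows that the order of $\eta\circ\gamma$ on $1+\ell\Z_\ell$ is a power of $\ell$ which is at least $\ell^k$. For $u\in\Z_\ell^\times$, the element $\diag(u,u)$ is central and lies in $U$, so it acts trivially on $V$. Hence
$$
\eta^-(\gamma(u))=\eta\big(\rec(\diag(u,u^{-1}))\big)=\eta(\gamma(u))^2.
$$
As $\ell$ is odd, the proposition follows.
\end{proof}

We now construct points on quadratic twists. Let $L_A$ be the Galois closure over $\Q$ of the compositum of $E(\sqrt{-1})$, $F_U$ and $F(A[2])$. Note that this field does not depend on the choice of a character $\eta$.

\begin{proposition}\label{proposition: twists}
Let $\eta$ be a character occurring in $V$. There is an integer $N\geq1$, outside which $\eta$ is unramified, with the following property. Let $E'$ be the ray class field of $E$ modulo $N$, and let $d$ be a product of distinct primes $q\nmid N$, each of which satisfies:
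\begin{enumerate}[i)]
\item $q$ splits completely in $L_A$;
\item $\eta^-(\sigma_\fQ)\neq1$ for every prime $\fQ$ of $E$ above $q$.
\end{enumerate}
Then $A^{(d)}(E')$ is infinite.
\end{proposition}

\begin{proof}
For $Z\in\cD$, write $\langle Z\rangle$ for the image of $\cl(Z)$ in $V$. Let $v\neq0$ be an eigenvector with character $\eta$. By the definition of $V$, it can be written as a finite sum
$$
v=\sum_i\alpha_i\,\varphi_i\langle Z_i\rangle,\qquad\alpha_i\in\Fbar,\quad\varphi_i\in\End(A),\quad Z_i=\sum_{b\in\mathcal B}n_{i,b}[b]\in\cD,
$$
where $\mathcal B\subseteq\widehat B^\times$ is finite. Choose $N$ divisible by the primes in $\Sigma$ and such that $b_\q\in U_\q$ for all $b\in\mathcal B$ and $\q\nmid N$. Multiplying each $b$ on the right by an element of $U$, we may assume that $b_\q=1$ for $\q\nmid N$. After replacing $N$ by a power, the group
$$
W\coloneqq\{t\in\widehat{\cO}_E^\times : t\equiv1 \bmod N\}
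$$
satisfies $b^{-1}Wb\subseteq U$ for all $b\in\mathcal B$. Then $\rec(W)=\Gal(E^{\ab}/E')$ fixes $v$, so $\eta$ is unramified outside $N$.

Let $d$ be as in the statement. Put $I\coloneqq\prod_{\q\mid d}\F_q^\times$, where $\q$ runs over the primes of $F$ dividing $d$ and $q$ is the prime below $\q$. Let $\varepsilon\colon I\to\{\pm1\}$ be the product of the Legendre symbols of the coordinates. For $a=(a_\q)\in I$, define
$$
g_a\coloneqq\prod_{\q\mid d}g_{\q,a_\q},\qquad Z_{i,a}\coloneqq\sum_{b\in\mathcal B}n_{i,b}[b\,g_a],\qquad P_i\coloneqq\sum_{a\in I}\varepsilon(a)Z_{i,a}.
$$
Multiplication by $\nr(g_a)$ permutes the geometric components of $X$. Hence $Z_{i,a}$ and $P_i$ belong to $\cD$.

We first check that $\cl(P_i)$ lies in $A^{(d)}(E')$. For $t\in W$, let $\nu(t)\in I$ have coordinates $t_\fQ/t_{\overline\fQ}$ modulo $q$. By \eqref{equation: reciprocity}, \eqref{equation: torus action} and the choice of $W$, we have $\rec(t)Z_{i,a}=Z_{i,\nu(t)a}$. Therefore $\rec(t)P_i=\varepsilon(\nu(t))P_i$. Every prime $q\mid d$ splits completely in $E$ and is congruent to $1$ modulo $4$, so
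$$
\varepsilon(\nu(t))=\prod_{q\mid d}\prod_{\q\mid q}\left(\frac{t_\fQ\,t_{\overline\fQ}}q\right)=\prod_{q\mid d}\left(\frac{\Nm_{E/\Q}(t)_q}q\right)=\chi_d(\rec(t)).
$$
The last equality is the compatibility of the Artin map with norms, together with the fact that $\chi_d$ corresponds to the Dirichlet character $\prod_{q\mid d}\big(\frac\cdot q\big)$. By \eqref{equation: twist}, we conclude that $\cl(P_i)\in A^{(d)}(E')$.

It remains to show that one of these points has infinite order. The signs $\varepsilon(a)$ are equal to $1$ in $\Fbar$. Applying Lemma \ref{lemma: norm relation} at each $\q\mid d$ in turn, we obtain
$$
\langle P_i\rangle=\Big\langle\sum_{a\in I}Z_{i,a}\Big\rangle=\prod_{\q\mid d}(T_\q-\sigma_\fQ-\sigma_{\overline\fQ})\langle Z_i\rangle .
$$
By $i)$ and Lemma \ref{lemma: even}, each $T_\q$ lies in $2\End(A)$. As $\Lambda$ is an $\End(A)$-module, $T_\q$ acts as zero on $V$. Since the $\varphi_i$ commute with $G$, it follows that
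$$
\sum_i\alpha_i\,\varphi_i\langle P_i\rangle=\prod_{\q\mid d}(\sigma_\fQ+\sigma_{\overline\fQ})\,v=\prod_{\q\mid d}\big(\eta(\sigma_\fQ)+\eta(\sigma_{\overline\fQ})\big)\,v.
$$
By $ii)$, the two summands in each factor are distinct elements of $\Fbar$, so the right-hand side is nonzero. Hence $\langle P_i\rangle\neq0$ for some $i$, and for this $i$ the point $\cl(P_i)$ is not torsion.
\end{proof}

We can now treat any finite number of Shimura curves simultaneously.

\begin{theorem}\label{theorem: Shimura}
For $1\leq j\leq s$, let $A_j$ be a nonzero quotient over $F_j$ of the Jacobian of a Shimura curve attached to a quaternion algebra $B_j$ over a totally real field $F_j$, and let $E_j\subseteq B_j$ be a totally imaginary quadratic extension of $F_j$. Then there exist finite abelian extensions $E_j'/E_j$ and a set $\cQ$ of primes of positive density such that $A_j^{(d)}(E_j')$ is Zariski dense in $A_j^{(d)}$, for every $j$ and every product $d$ of distinct primes in $\cQ$.
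\end{theorem}

\begin{proof}
Replacing each $A_j$ by the list of its simple factors, we may assume that it is simple. Let $\widetilde A_j$ be the quotient of the corresponding Jacobian by the sum of its simple abelian subvarieties not isogenous to $A_j$. This is a stable quotient, isogenous to a power of $A_j$.

Let $L$ be the compositum of the fields $L_{\widetilde A_j}$. By Proposition \ref{proposition: large order} applied to $\widetilde A_j$, we may choose characters $\eta_j$, occurring in the respective spaces $V$, such that $\theta_j\coloneqq\eta_j^-$ has order $r_j>s[L:\Q]$. Regard $\theta_j$ as a character of $G_{E_j}$. For $\tau\in G_\Q$, the character $g\mapsto\theta_j(\tau g\tau^{-1})$ of $G_L$ only depends on the coset $G_{E_j}\tau$, and it has order at least $r_j/[L:E_j]$. For the Haar probability measure on $G_L$, the union of the kernels of all these characters therefore has measure at most
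$$
\sum_{j=1}^s\frac{[E_j:\Q]\,[L:E_j]}{r_j}<1.
$$
Its complement in $G_L$ is a nonempty open and closed subset of $G_\Q$, stable under conjugation. By the Chebotaryov density theorem, the primes whose Frobenius elements lie in this complement have positive density.

Let $N_j$ and $E_j'$ be given by Proposition \ref{proposition: twists} for $\widetilde A_j$ and $\eta_j$, and let $\cQ$ consist of those of the above primes which divide no $N_j$. The primes in $\cQ$ satisfy conditions $i)$ and $ii)$ of that proposition for every $j$. Thus $\widetilde A_j^{(d)}(E_j')$, and hence $A_j^{(d)}(E_j')$, is infinite for every product $d$ of distinct primes in $\cQ$.

The ray class field $E_j'$ is Galois over $F_j$. So the identity component of the Zariski closure of $A_j^{(d)}(E'_j)$ is a nonzero abelian subvariety defined over $F_j$. Since $A_j^{(d)}$ is simple, this subvariety is the whole of $A_j^{(d)}$.
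\end{proof}

If all the factors in Theorem \ref{theorem: main} come from Shimura curves, then that theorem follows by taking for $K'$ the compositum of $K$ with the fields $E_j'$.

\section{Proof of Theorem \ref{theorem: main}: case $ii)$}\label{section: case ii}

We use algebraic Hecke characters with values in $\Qbar$, for which we refer to \cite[Chapter 0]{Sch88}. Fix a prime $\ell$ and an embedding $\Qbar\hookrightarrow\Qbar_\ell$, and write $\xi_\ell$ for the $\ell$-adic Galois character attached to an algebraic Hecke character $\xi$. If $\xi$ and $\xi'$ have the same infinity type, then $\xi_\ell/\xi'_\ell$ has finite order. Every CM type of a CM field is the infinity type of an algebraic Hecke character of that field.

Let $A$ be a nonzero abelian variety with complex multiplication over $K$. Its simple factors also have complex multiplication over $K$. By the main theorem of complex multiplication (see \cite[\S7]{ST68}), we have
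\begin{equation}\label{equation: CM decomposition}
V_\ell(A)\otimes\Qbar_\ell\simeq\bigoplus_{\xi\in\Xi}\xi_\ell,
\end{equation}
where $\Xi$ is a finite family of algebraic Hecke characters of $K$, stable under the action of $G_\Q$ on their values. The infinity type of each $\xi\in\Xi$ has the form $\Psi\circ\Nm_{K/E}$, where $E\subseteq K$ is a CM field and $\Psi$ is a CM type of $E$.

We shall use the following standard consequence of the Jacquet--Langlands correspondence and of the description of the cohomology of Shimura curves; see \cite{JL70}, \cite[\S2]{Car86b} and \cite[\S3.2]{YZZ13}.

\begin{theorem}\label{theorem: JL}
Let $B$ be a quaternion algebra over a totally real field $F$, split at exactly one real place. Let $\pi$ be the automorphic representation of a cuspidal Hilbert newform over $F$ of parallel weight $2$. Suppose that $\pi$ is special or supercuspidal at every finite place where $B$ ramifies. Then, for $U$ small enough, the Jacobian $J$ has a nonzero quotient $A_\pi$ over $F$ such that every irreducible constituent of $V_\ell(A_\pi)\otimes\Qbar_\ell$ is the two-dimensional Galois representation attached to a Galois conjugate of $\pi$.
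\end{theorem}

It is well known that abelian varieties with complex multiplication appear in Albanese varieties of Shimura varieties; see \cite[Theorem 1.1]{Liu21} for a precise statement in the unitary case. We need the following version, in which the field of definition is controlled.

\begin{proposition}\label{proposition: parametrisation}
Let $A$ be a nonzero abelian variety with complex multiplication over $K$. There exist a nonzero abelian variety $A'$ over $K$ which comes from a Shimura curve, a finite abelian extension $K_1/K$, an integer $m\geq1$, and a homomorphism $A'_{K_1}\to A_{K_1}^m$ with finite kernel.
\end{proposition}

\begin{proof}
Pick $\xi\in\Xi$, with infinity type $\Psi\circ\Nm_{K/E}$. Let $F$ be the maximal totally real subfield of $E$, and let $\p$ be a prime of $F$ which is inert in $E$. Choose an algebraic Hecke character $\psi$ of $E$ of infinity type $\Psi$. Every character of finite order of $E_\p^\times$ is the local component of a Hecke character of finite order. After multiplying $\psi$ by such a character, we may therefore assume that $\psi_\p\neq\psi_\p\circ c$.

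Let $\pi$ be the automorphic induction of $\psi$ to $F$ \cite[\S12]{JL70}. Since $\Psi$ is a CM type, $\pi$ is attached to a cuspidal Hilbert newform of parallel weight $2$. Its Galois representation is the induction of $\psi_\ell$ from $G_E$ to $G_F$, and it is supercuspidal at $\p$.

Let $B$ be a quaternion algebra over $F$ which is ramified at all real places but one, is ramified at $\p$ if and only if $[F:\Q]$ is even, and is split elsewhere. No place at which $B$ ramifies splits in $E$, so $E$ embeds in $B$. Let $A_\pi$ be given by Theorem \ref{theorem: JL}, and let $A'$ be its base change to $K$. Then $A'$ comes from a Shimura curve.

The restriction of $V_\ell(A_\pi)\otimes\Qbar_\ell$ to $G_E$ is a sum of $\ell$-adic characters attached to $G_\Q$-conjugates of $\psi$ and of $\psi\circ c$. As $E$ is a CM field, the infinity type of $\psi\circ c$ is the complex conjugate of $\Psi$. So the infinity types of all these characters are $G_\Q$-conjugates of $\Psi$. Since $\Xi$ is stable under $G_\Q$, every constituent of $V_\ell(A')\otimes\Qbar_\ell$ is thus the product of a constituent of \eqref{equation: CM decomposition} and a character of $G_K$ of finite order.

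Let $K_1$ be the abelian extension of $K$ cut out by these finitely many characters of finite order. Every constituent of $V_\ell(A'_{K_1})\otimes\Qbar_\ell$ is then a constituent of $V_\ell(A_{K_1})\otimes\Qbar_\ell$. By Faltings' semisimplicity and isogeny theorems \cite{Fal83}, every simple factor of $A'_{K_1}$ admits a nonzero homomorphism to $A_{K_1}$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
The conclusion is invariant under isogeny over $K$. We may thus assume that $A=A_1\times\dots\times A_s$, where each $A_j$ is nonzero and either comes from a Shimura curve, or is simple with complex multiplication over $K$. In the first case put $A_j'\coloneqq A_j$ and $K_j\coloneqq K$. In the second case, let $A_j'$ and $K_j$ be the abelian variety and the field given by Proposition \ref{proposition: parametrisation}.

Apply Theorem \ref{theorem: Shimura} to the quotients of Jacobians of which $A'_1,\dots,A'_s$ are the base changes. We obtain a set $\cQ$ and abelian extensions $E_j'$ of subfields $E_j\subseteq K$. Let $K'$ be the compositum of all the $K_j$ and $E'_j$. It is a finite abelian extension of $K$.

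Let $d$ be a product of distinct primes in $\cQ$. For every $j$, the $K'$-points of the twist of $A_j'$ by $\chi_d$ are Zariski dense. In the first case this says that $A_j^{(d)}(K')$ is Zariski dense. In the second case, Proposition \ref{proposition: parametrisation} and \eqref{equation: twist} show that $A_j^{(d)}(K')$ is infinite. As $K'/K$ is Galois, the identity component of its Zariski closure is defined over $K$, and so it equals $A_j^{(d)}$ by simplicity. Taking the product over $j$ finishes the proof.
\end{proof}

\section{Ranks over $K^{\ab}$ and over $K'\Q^{\ab}$}\label{section: consequences}

We end by deducing the two corollaries stated in \S\ref{section: introduction}.

\begin{proof}[Proof of Corollary \ref{corollary: FJ}]
For $ii)$ we may first enlarge $K$, so in both parts we may assume that $A$ has complex multiplication over $K$. Let $K'$ and $\cQ$ be as in Theorem \ref{theorem: main}. Let $A_0$ be a nonzero quotient of $A$ over $K^{\ab}$, for instance $A$ itself. Enlarging $K'$ inside $K^{\ab}$, we may assume that $A_0$ and the quotient map are defined over $K'$. Then $A_0^{(d)}(K')$ is Zariski dense, and so of positive rank, for every product $d$ of distinct primes in $\cQ$.

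Let $q_1,q_2,\dots$ be distinct primes in $\cQ$ which are unramified in $K'$. The $2^k$ characters $\chi_d$ with $d\mid q_1\cdots q_k$ have distinct restrictions to $G_{K'}$. By \eqref{equation: twist}, each of them occurs in $A_0\big(K'(\sqrt{q_1},\dots,\sqrt{q_k})\big)\otimes\Q$, so this space has dimension at least $2^k$. All the fields involved lie in $K'\Q^{\ab}\subseteq K^{\ab}$, and both parts follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary: elliptic}]
An elliptic curve over $\Q$ is a quotient of the Jacobian of a modular curve \cite{BCDT01}. An elliptic curve over a totally real field becomes modular over a totally real finite extension $F$; see Wintenberger's appendix to \cite{Nek09}. Let $\pi$ be the corresponding representation. If the $j$-invariant is not integral at a prime $\p$ of $F$, then $\pi$ is special at $\p$ by local--global compatibility \cite{Car86b,Tay89}. Choose $B$ ramified at all real places but one, and at no finite place other than possibly $\p$. By Theorem \ref{theorem: JL} and \cite{Fal83}, the curve is a quotient over $F$ of the Jacobian of a Shimura curve attached to $B$.

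Every quaternion algebra over a totally real field contains a totally imaginary quadratic extension of that field. The corollary now follows from Theorem \ref{theorem: Shimura}, with $K'$ the compositum of the fields $E'_j$.
\end{proof}

\begin{remark}
Every imaginary quadratic field embeds in $\mathrm M_2(\Q)$. So if all the curves in Corollary \ref{corollary: elliptic} are defined over $\Q$, then $K'$ may be taken to be abelian over any prescribed imaginary quadratic field.
\end{remark}

The extension $K'/K$ has two sources. It absorbs the characters of finite order in Proposition \ref{proposition: parametrisation}, and it contains the field of definition of the CM points chosen in Proposition \ref{proposition: twists}. Our argument gives no explicit bound on its degree. What remains of the question of Frey and Jarden for abelian varieties with complex multiplication is the following.

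\begin{question}\label{question: final}
Let $A$ be a nonzero abelian variety over $K$ which has complex multiplication over some finite extension of $K$. Does $A$ have infinite rank over $K\Q^{\ab}$ itself?
\end{question}

\end{document}
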